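\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\setlist[enumerate]{leftmargin=2.2em}
\setlist[itemize]{leftmargin=1.8em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\bbR}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\st}{\mathsf t}
\newcommand{\sx}{\mathsf x}
\newcommand{\sv}{\mathsf v}
\newcommand{\sT}{\mathsf T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sff}{\mathsf f}
\newcommand{\calB}{\mathcal B}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calJ}{\mathcal J}
\newcommand{\calP}{\mathcal P}
\newcommand{\calU}{\mathcal U}
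\newcommand{\Sp}{\mathrm{Sp}(6,\bbR)}

\begin{document}

\title{Finite time blow-up for three-dimensional Vlasov--Poisson in low regularity Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Vlasov--Poisson equation on $\bbR^3\times\bbR^3$, attractive or repulsive, is not globally well-posed in $H^s$ for $5/4<s<2$, a range in which it is known to be locally well-posed. For every $s<2$ and $p<\infty$, we construct a nonnegative, compactly supported solution in $H^s\cap L^p$, smooth away from one point, whose density and $H^1$ norm blow up in finite time. Thus boundedness of the data in the global regularity theorems of Pfaffelmoser and Lions--Perthame cannot be weakened to any $L^p$ condition with $p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the global Cauchy problem for the Vlasov--Poisson equation in three dimensions. The unknown is a distribution $f(t,x,v)\ge0$, with $x,v\in\bbR^3$, which solves
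\begin{equation}\label{eq:VP}\tag{VP}
\left\{
\begin{aligned}
&\rd_tf+v\cdot\nb_xf+E\cdot\nb_vf=0,\\
&E=K*\rho,\qquad \rho=\int_{\bbR^3}f\,dv,\qquad K(x)=\pm\frac{x}{4\pi|x|^3}.
\end{aligned}
\right.
\end{equation}
The upper sign gives the repulsive force of a plasma, and the lower sign gives gravitation.

Smooth, compactly supported solutions are global \cite{Pf,LP,Sch}. More generally, bounded data with compact support give global solutions whose density is bounded on every finite time interval. On the other hand, Jeong and Tae \cite{JT} proved that \eqref{eq:VP} is locally well-posed in $(H^s\cap L^1)(\bbR^6)$ for $s>5/4$, for data with compact support in $v$. When $s\le3$ such data need not be bounded, and one may ask whether their solutions are still global. Our main result shows that in general they are not.

\begin{theorem}\label{thm:main}
Fix either sign in \eqref{eq:VP}, and let $1\le s<2$, $2\le p<\infty$ and $\varepsilon>0$. There exist $T\in(0,\varepsilon)$ and a nonnegative solution
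\[
f\in C([0,T);H^s(\bbR^6))\cap C([0,T];L^p(\bbR^6))
\]
of \eqref{eq:VP} with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For every $t\in[0,T]$, the function $f(t)$ is supported in $\{|x|+|v|\le\varepsilon\}$, is $C^\infty$ away from a single point, and satisfies $\nrm{f(t)}_{L^p}\le\varepsilon$.
\item The density belongs to $L^\infty([0,T'];C^{1/7}(\bbR^3))$ for every $T'<T$.
\item The solution blows up at time $T$: we have $f(T)\notin H^1$,
\[
\lim_{t\uparrow T}\nrm{f(t)}_{H^1}=\infty,\qquad\text{and}\qquad\limsup_{t\uparrow T}\,(T-t)^2\nrm{\rho(t)}_{L^\infty}=\infty.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Several comments are in order.
\begin{itemize}
\item For $s>5/4$, the solution above is the unique $H^s$ solution of \cite{JT}, and $T$ is its maximal time of existence. By Loeper's theorem \cite{Loeper}, it is also the only weak solution with this datum and bounded density on $[0,T']$, for any $T'<T$.
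\item The velocities and the force stay bounded up to time $T$. Hence the classical continuation criterion, boundedness of the velocity support, fails for $H^s$ solutions. Also $\rho$ stays bounded in $L^p$, so no mass collapses.
\item Free transport preserves $H^s$, so the singularity is a nonlinear effect. It is not the ballistic focusing of an initial singularity.
\item The restriction $s<2$ appears because the datum concentrates near surfaces of codimension four in $\bbR^6$. Compactly supported data in $H^s$ with $s>3$ are bounded, so their density cannot blow up. We leave the range $2\le s\le3$ open. We do not claim that the blow-up is stable.
\end{itemize}
\end{remark}

\subsection{Motivation and mechanism of blow-up}
A stated aim of \cite{JT} is to have a setting in which the evolution of singular structures in the data can be followed. Velocity averaging hides such structures from the density for a short time. Theorem \ref{thm:main} says that they can reorganize themselves and become visible to the density in finite time.

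The solution is a sum $f=\sum_{k\ge1}f^k$ of smooth \emph{generations}, each made of three thin beams. The beams of $f^k$ focus on three hollow tubes of radius about $\ell_k$ around a common point, and keep a very large density there for a short time. The field inside the tubes acts on the next generation as a system of lenses. It stretches $f^{k+1}$ exponentially and aims it at three much thinner tubes. The durations of these stages are summable.

The exponent $2$ can be read off as follows. Focusing at scale $\ell$ requires a beam with two widths equal to $\ell$ in phase space and four widths of order one. Such a beam is the image, under a hyperbolic symplectic map, of a beam with four widths equal to $\ell^{1/2}$. If the amplitude is $a$, the latter has $H^s$ norm $a\ell^{(2-s)/2}$. For $s<2$ we can therefore take $a$ to be a negative power of $\ell$.

The main difficulty is precision. The lens formed by $f^k$ is known only up to an error that is a small power of $\ell_k$, but it must aim $f^{k+1}$ within $\ell_{k+1}$, which is smaller than every power of $\ell_k$. Mere instability of characteristics is not enough. We show that the currents in the beams can be adjusted so that the flow through the lens has \emph{exactly} a prescribed Taylor polynomial of high order. All adjustments are made at once by a fixed point argument.

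\subsection{Previous works on well-posedness and blow-up}
For the classical theory we refer to \cite{Horst,Glassey,Rein}. Classical solutions of the attractive problem can blow up in dimensions four and higher \cite{Horst2}. In three dimensions this is excluded by \cite{Pf,LP,Sch}, whose arguments use the bound on $\nrm{f}_{L^\infty}$.

The local theory of \cite{JT} was extended to $H^{s,p}$ by Tae \cite{Tae}. Nguyen \cite{Ng} proved local well-posedness in an anisotropic class with very little regularity, and Baradat, Ertzbischoff and Han-Kwan \cite{BEH} treat data that are measures in $v$. In the negative direction, Chen, Jeong, Nguyen and Tae \cite{CJNT} showed that the flow is discontinuous in $L^p_xL^\infty_v$. Huang, Wu and Xiong \cite{HWX} proved non-uniqueness for bounded data with unbounded velocity support, by a construction that also involves amplification. We are not aware of an earlier example of blow-up for \eqref{eq:VP} in a space $H^s(\bbR^6)$ where the equation is locally well-posed.

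The theorem is analogous to Elgindi's blow-up of $C^{1,\alpha}$ solutions of the Euler equations \cite{El}. The use of infinitely many pieces, each amplified by its predecessors, follows the idea of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. The picture of a device that builds a smaller and faster copy of itself is due to Tao \cite{Tao}. From control theory we borrow Coron's return method \cite{Coron}, which Glass \cite{Glass} applied to Vlasov--Poisson, and the saturation technique of Jurdjevic and Kupka \cite{JK}. Correcting aberrations with multipoles and factorizing symplectic jets are classical in beam optics \cite{Scherzer,DF}.

\subsection{Organization of the paper}
In \S\ref{sec:control} we design an ideal lens. The generations are constructed in \S\ref{sec:const}, and \S\ref{sec:apriori} contains the inductive estimate for them. Theorem \ref{thm:main} is proved in \S\ref{sec:blowup}. A controllability lemma and a sublevel set estimate are proved in the Appendix.

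Throughout, we fix
\[
\eta=\min\Big\{10^{-3},\frac{2-s}{40},\frac1{8p}\Big\},\qquad m=\lceil2/\eta\rceil.
\]
Constants $C$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $s$ and $p$.

\section{Control of Characteristics}\label{sec:control}

\subsection{Symplectic jets}
The \emph{jet} of a map of $\bbR^6$ is its Taylor polynomial of degree $m$ at the origin. Let $\calG$ be the Lie group of jets that fix the origin and preserve $dv\wedge dx$ up to order $m-1$. Let $\calJ\simeq\bbR^6\times\calG$ be the manifold obtained by allowing a constant term. The flow maps of $\ddot x=\nb\phi(t,x)$ have jets in $\calJ$. Through Hamiltonian vector fields, the tangent space of $\calJ$ at the identity is the space $\calP$ of polynomials on $\bbR^6$ of degree at most $m+1$ without constant term. Put $D=\dim\calP$.

Write $w_1=x_2+\mathrm ix_3$, $w_2=x_3+\mathrm ix_1$ and $w_3=x_1+\mathrm ix_2$. Let $\calH$ be the real span of $\operatorname{Re}w_a^\nu$ and $\operatorname{Im}w_a^\nu$ for $1\le a\le3$ and $1\le\nu\le m+1$. It contains all linear forms and all harmonic quadratic forms. The following lemma is proved in the Appendix.

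\begin{lemma}\label{lem:control}
There are potentials $\phi_c\in C_c^\infty((0,1);\calH)$, depending affinely on $c\in\bbR^D$, with the following properties. The potential $\phi_0(t)$ is a quadratic form. If $\Xi(c)$ is the jet of the time-one map of $\ddot x=\nb\phi_c(t,x)$, then $\Xi(0)$ is the identity, and $\Xi:\bbR^D\to\calJ$ is a local diffeomorphism at $0$.
\end{lemma}

\subsection{The ideal lens}
Fix a rotation $R$ such that, with $d_i=Re_i$, none of the vectors $d_i$ and $d_i-d_{i'}$ ($i\ne i'$) is parallel to a coordinate axis. Given an integer $N\ge2$, choose a smooth function $\psi$ with
\[
\psi(t)=\tfrac32-t\quad(t\le0),\qquad 1\le\psi(t)\le2\quad(0\le t\le N),\qquad\psi(t)=N+1-t\quad(t\ge N),
\]
whose derivatives are bounded independently of $N$. The three beams treated by the lens will follow
\[
y_i(t)=-\psi(t)d_i,\qquad Y_i=(y_i,\dot y_i),\qquad i=1,2,3.
\]
These curves meet at the origin at time $N+1$, with velocities $d_i$. A \emph{control} is an array $c=(c_{ij})$, $1\le i\le3$, $1\le j\le N$, of vectors in $\bbR^D$ with $|c_{ij}|\le\alpha$. The constant $\alpha\le1$ is fixed below.

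\begin{lemma}\label{lem:lens}
To each control $c$ we can assign, continuously, a smooth potential $P_c(t,x)$ and smooth \emph{currents} $g_a(t,w)\ge0$, where $w\in e_a^\perp$ and $a=1,2,3$. Their derivatives are bounded locally in space, uniformly in $t$, $N$ and $c$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item We have $P_c=0$ for $t\notin[0,N]$, and $P_c=O(|x|^3)$ near $x=0$. For $t\in[j-1,j]$,
\[
P_c(t,y_i(t)+x)=\ddot y_i(t)\cdot x+\phi_{c_{ij}}(t-j+1,x)+O(|x|^{m+3}).
\]
\item The current $g_a$ is supported in $[-\frac12,N+\frac12]\times\{4\le|w|\le5\}$, and $\int g_a(t,w)\,dw\ge1$ for $0\le t\le N$. Moreover,
\begin{equation}\label{eq:wire}
\sum_{a=1}^3\int_{e_a^\perp}\int_\bbR K(x-w-\zeta e_a)\,g_a(t,w)\,d\zeta\,dw=\nb P_c(t,x)\qquad\text{for }|x|<4.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a linear way of writing the elements of $\calH$ as $\sum_a\operatorname{Re}p_a(w_a)$, where the $p_a$ are complex polynomials vanishing at $0$. For each $a$, the four nodes $0,w_a(y_1),w_a(y_2),w_a(y_3)$ are uniformly separated when $t\in[0,N]$. Hermite interpolation to order $m+2$ at these nodes gives (i), with $P_c=\sum_a\operatorname{Re}\tilde p_a(t,w_a)$. The polynomials $\tilde p_a$ have bounded degree and vanish at $0$.

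Identify $e_a^\perp$ with $\mathbb C$. The $\zeta$-integral of $K$ in \eqref{eq:wire} is $\pm\frac1{2\pi}\nb_x\log|w_a(x)-w|$, and
\[
\log|w_a-w|=\log|w|-\operatorname{Re}\sum_{\nu\ge1}\frac1\nu\Big(\frac{w_a}{w}\Big)^\nu\qquad\text{for }|w_a|<|w|.
\]
Let $\chi_0\ge0$ be a nonzero bump function on $(4,5)$. For $b\in\mathbb C$ and $\nu\ge1$, the current $\chi_0(|w|)\operatorname{Re}(bw^\nu)$ thus produces a nonzero real multiple of $\nb\operatorname{Re}(bw_a^\nu)$, while $\chi_0(|w|)$ produces no field in $|x|<4$. This gives signed currents satisfying \eqref{eq:wire}. We add a large multiple of $\chi_0(|w|)$, times a cutoff in time equal to $1$ on $[0,N]$.
\end{proof}

Let $F(t,x)$ be a gradient force, and let $\Phi_{t,t'}$ be its phase space flow from time $t'$ to time $t$. Put $S(x,v)=(x+v,v)$. We define $J_{ij}[F]\in\calJ$ to be the jet of
\[
\begin{aligned}
z&\mapsto\Phi_{j,j-1}(Y_i(j-1)+z)-Y_i(j)&&\text{if }j<N,\\
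z&\mapsto S^{-1}\big(\Phi_{N+1,N-1}(Y_i(N-1)+z)-Y_i(N+1)\big)&&\text{if }j=N.
\end{aligned}
\]
Suppose that
\begin{equation}\label{eq:close}
\nrm{F(t)-\nb P_c(t)}_{C^{m+1}(|x|\le3)}\le\alpha^2\qquad\text{for }0\le t\le N+1.
\end{equation}
Since $\phi_0$ is quadratic, the characteristic starting from $Y_i(j-1)$ stays within $O(\alpha)$ of $Y_i$ during the $j$th step. Along it, the remainder in Lemma \ref{lem:lens}(i) and its derivatives up to order $m+1$ are $O(\alpha^2)$. Hence $J_{ij}[F]=\Xi(c_{ij})+O(\alpha^2)$. We fix $\alpha$ small, and a continuous map $\kappa:\calJ\to\bbR^D$ equal to $\Xi^{-1}$ on $\Xi(\{|c|\le2\alpha\})$, so that \eqref{eq:close} implies
\begin{equation}\label{eq:robust}
J_{ij}[F]\in\Xi(\{|c|\le2\alpha\}),\qquad|\kappa(J_{ij}[F])-c_{ij}|\le\alpha/4,
\end{equation}
and so that the characteristic just mentioned stays within $1/10$ of $Y_i$. The set $\calU=\Xi(\{|c|<\alpha/2\})$ is a neighborhood of the identity in $\calJ$.

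When the beam $i$ is fixed, we write $z=(q,u)\in\bbR^6$ and split $q=q_\parallel d_i+q_\perp$ and $u=u_\parallel d_i+u_\perp$. We fix $\beta>0$ so small that $\calU$ contains the hyperbolic maps
\[
h_i(q,u)=(q_\parallel d_i+e^{-\beta}q_\perp,\ u_\parallel d_i+e^\beta u_\perp).
\]
Large jets will be reached in logarithmically many steps.

\begin{lemma}\label{lem:word}
Let $A\ge2$ and let $n'\ge C\log A$ be an integer. If $J\in\calG$ has identity linear part and coefficients at most $A$, then $S^{-1}J=J_{n'}\circ\cdots\circ J_1$ with factors in $\calU\cap\calG$ that depend continuously on $J$.
\end{lemma}

\begin{proof}
Homogeneous polynomials of degree $\nu$ have a basis of powers $l^\nu$ of linear forms. Removing the nonlinear terms of $J$ one degree at a time, we write $J$ as a fixed number of factors $\exp(b\,l^\nu)$ with $3\le\nu\le m+1$. Here $\exp$ denotes the time-one Hamiltonian map, and each $b$ is a polynomial in the coefficients of $J$. For each $l$, choose $U\in\Sp$ with $U^{\pm1}\in\calU$ and $l\circ U=e^{\beta'}l$ for some $\beta'>0$. Then
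\[
\exp(b\,l^\nu)=U^{-j}\circ\exp(be^{-\beta'\nu j}l^\nu)\circ U^j,
\]
and the middle factor lies in $\calU$ for a suitable $j=O(\log A)$ independent of $J$. Finally, $S^{-1}$ is a product of boundedly many small shears. We pad the product with identities.
\end{proof}

\section{Construction of Solution}\label{sec:const}

\subsection{Scales and frames}
Let $L_0$ be large. It is chosen last, and no constant depends on it or on $k$. For $k\ge0$ set
\[
L_{k+1}=L_k^2,\qquad\ell_k=e^{-L_k},\qquad\theta_k=\ell_k^\eta,\qquad\tau_k=\theta_0^2\cdots\theta_k^2,
\]
\[
n_k=\Big\lfloor\frac1{2\beta}\log\frac{\theta_{k+1}\ell_k}{\ell_{k+1}}\Big\rfloor,\qquad N_k=n_k+\lceil L_k^{3/2}\rceil+1,\qquad t_0=\tau_0,\qquad t_{k+1}=t_k+(N_k+1)\tau_k,
\]
and $T=\lim t_k$. Then $N_k\simeq L_k^2$, $\theta_k^3\le\tau_k\le\theta_k^2$, and $T-t_k\le(N_k+2)\tau_k$. When $k$ is fixed, we abbreviate
\[
\ell=\ell_{k+1},\quad\theta=\theta_{k+1},\quad\delta=\ell_{k+1}/\ell_k,\quad n=n_k,\quad N=N_k,\quad\Lambda=\exp(L_k^{3/2}),
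\]
and write $X\lessapprox Y$ for $X\le\Lambda^CY$. Fixed powers of $\ell_k^{-1}$, $\tau_k^{-1}$ and $N_{k+1}$ are $\lessapprox1$. On the other hand, $\Lambda^C$ is smaller than any fixed positive power of $1/\theta$ once $L_0$ is large.

We shall construct generations $f^k$ on $[0,T]$ for $k\ge1$, with densities $\rho^k$ and fields $E^k=K*\rho^k$. The process is started by a smooth external force $E^0$ which vanishes for $t\ge t_1$, and we put $f^0=0$. The solution in Theorem \ref{thm:main} will be the restriction of $\sum_kf^k$ to $[t_1,T]$, where there is no forcing.

Let $E^{\le k}=E^0+\dots+E^k$, and let $\Gamma_k=(\gamma_k,\dot\gamma_k)$ be the characteristic of $E^{\le k}$ with $\Gamma_k(0)=0$. Put $\Gamma_{-1}=0$. \emph{Frame $k$} is the system of coordinates $(\st,\sx,\sv)$ given by
\[
t=t_k+\tau_k\st,\qquad x=\gamma_{k-1}(t)+\ell_kR^k\sx,\qquad v=\dot\gamma_{k-1}(t)+\ell_k\tau_k^{-1}R^k\sv.
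\]
In this frame we measure $\rho$ in units of $\tau_k^{-2}$ and $f$ in units of $\tau_k\ell_k^{-3}$, which leaves the law $E=K*\rho$ unchanged. The characteristics of $E^{\le k}$ solve $\ddot\sx=F_k(\st,\sx)$, where
\[
F_k=\tau_k^2\ell_k^{-1}R^{-k}\big(E^{\le k}(t,x)-\ddot\gamma_{k-1}(t)\big).
\]
We denote by $\sG(\st)=(\mathsf g,\dot{\mathsf g})(\st)$ the curve $\Gamma_k$ written in frame $k$. The \emph{$k$th window} is the interval $t\in[t_k-\tau_k,T]$. In frame $k$ it reads $\st\in[-1,\sT]$, with $N+1<\sT<N+1+\theta$.

\subsection{The generations}
The construction depends on two families of parameters. For $k\ge0$, let $c^k$ be a control with $N_k$ steps, and let $g^k_a$ be its currents. For $k\ge1$, let $(\mu_k(t))_{0\le t\le T}$ be a curve of nonnegative measures on the closed unit ball of $\bbR^3$. We require it to have mass at most $2\ell_{k+1}^{19/10}$ and to be $1$-Lipschitz in the bounded Lipschitz norm. It is a guess for the density of the later generations. The set $\mathcal X$ of all parameters is convex, and compact in the product of the uniform topologies.

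Let $K_k$ be the convolution of $K$ with a radial mollifier of radius $\ell_k/4$, and put $B^k=K_k*\mu_k$. By the mean value property,
\begin{equation}\label{eq:newton}
K_k(x)=K(x)\qquad\text{for }|x|\ge\ell_k/4.
\end{equation}

Define $E^0$ by $F_0=\nb(\chi_1P_{c^0})$, where $\chi_1\in C_c^\infty(\bbR^3)$ equals $1$ on $|\sx|\le4$. Fix a smooth function $\chi\ge0$ of integral one, supported in the unit ball of $\bbR^3$. Suppose that $E^{\le k}$ is known, and introduce the profiles
\begin{equation}\label{eq:profile}
\sff_i(q,u)=\theta^{-7}\,g_i^{k+1}\Big(-\frac{q_\parallel}{\theta^2},\frac{R^{-1}q_\perp}{\delta}\Big)\,\chi\Big(\frac u\theta\Big),\qquad i=1,2,3.
\end{equation}
They are supported in $\{|q_\parallel|\le\theta,\ |q_\perp|\le5\delta,\ |u|\le\theta\}$. In frame $k$, at time $\st=0$, consider the distribution
\begin{equation}\label{eq:data}
z\mapsto\sum_{i=1}^3\sff_i\big(h_i^n(z-Y_i(0))\big).
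\end{equation}
Transport it back to $t=0$ by the flow of $E^{\le k}$, and call the result $f^{k+1}(0)$. Then let $f^{k+1}$ be the solution of
\begin{equation}\label{eq:gen}
\rd_tf^{k+1}+v\cdot\nb_xf^{k+1}+\big(E^{\le k}+K*\rho^{k+1}+B^{k+1}\big)\cdot\nb_vf^{k+1}=0.
\end{equation}
The part of $f^{k+1}$ that comes from the $i$th term of \eqref{eq:data} is its $i$th \emph{beam}.

We recall the classical theory \cite{Horst,Glassey,Rein}, which is unaffected by an external force in $C([0,T];C_b^\infty)$. Smooth compactly supported data give a unique smooth solution. It continues as long as its velocity support is bounded, and depends continuously on the data and the force. By \eqref{eq:profile}, the mass of $f^{k+1}$ is $\lessapprox\theta^{-2}\ell^2$ and its supremum is $\lessapprox\theta^{-7}$. Since $\nrm{K*\rho}_{L^\infty}\lesssim\nrm\rho_{L^1}^{1/3}\nrm\rho_{L^\infty}^{2/3}$, we obtain
\begin{equation}\label{eq:crude}
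\nrm{f^k}_{L^1}\le\ell_k^{19/10},\qquad\nrm{f^k}_{L^\infty}\le\theta_k^{-8},\qquad\nrm{E^k}_{L^\infty}\le\ell_k^{3/5},\qquad\nrm{B^k}_{C^{2m+4}}\le\ell_k^2
\end{equation}
as long as $|v|\le1$ on the support of $f^k$. The bound for $E^k$ also holds for $k=0$. All forces are therefore $O(\ell_0^{3/5})$. By induction on $k$ and a continuity argument, each $f^k$ exists on $[0,T]$ and is supported in $\{|x|+|v|\le\ell_0^{1/2}\}$, for every choice of parameters.

\subsection{The targets}
The beams of $f^{k+1}$ must be aimed at the moving point $\gamma_k$, taking into account the tidal force of the earlier generations. Let $\sigma=\st-N-1$ and
\[
\tilde F(\sigma,x)=F_k(\st,\mathsf g(\st)+x)-F_k(\st,\mathsf g(\st)),\qquad\mathcal Q=[-\theta^2,\sT-N-1]\times\{|x|\le100\theta\}.
\]
Call a polynomial $W(\sigma,x)$ \emph{admissible} if it has degree at most $m+1$, its coefficients are at most $\exp(L_k^{5/4})$ in size, and $W(\sigma,0)=0$, $\nb_xW(\sigma,0)=0$. From now on, $W$ is the admissible polynomial that minimizes $\nrm{\tilde F-\nb_xW}_{L^2(\mathcal Q)}$. As a projection onto a compact convex set, it depends continuously on $\tilde F$.

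For small $z=(q,u)$, consider the solution of $\ddot x=\nb_xW(\sigma,x)$ which at time $\sigma=-q_\parallel$ satisfies
\[
x=q_\perp,\qquad\dot x=u_\perp+\big(1+2u_\parallel-|u_\perp|^2+2W(-q_\parallel,q_\perp)\big)^{1/2}d_i.
\]
We call $(q,u)$ the \emph{crossing coordinates} of this trajectory, and define
\[
\Theta_{i,\sigma}(z)=(x(\sigma),\dot x(\sigma)),\qquad\Theta_i=\Theta_{i,0}-(0,d_i).
\]
At the crossing, the energy $H=\frac12|v|^2-W$ equals $\frac12+u_\parallel$. So the invariant Poincar\'e--Cartan form $dv\wedge dx-dH\wedge d\sigma$ restricts to $du\wedge dq$ on the hypersurface $x\cdot d_i=0$, and $\Theta_{i,\sigma}$ is symplectic. Also $\Theta_i(z)=z+O(|z|^2)$ as $z\to0$, and the coefficients of its jet are at most $\exp(CL_k^{5/4})$. For $|z|\le\theta^{1/2}$ and $|\sigma|\le\theta$, the maps $\Theta_{i,\sigma}$ are $C^1$-close to translations, and their derivatives of each fixed order are $\lessapprox1$.

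We now define the \emph{target jets} $J^{k*}_{ij}$.
\begin{itemize}
\item For $1\le j\le n$, the target is $h_i$.
\item For $n<j<N$, the targets are the $\lceil L_k^{3/2}\rceil$ successive factors of the jet of $S^{-1}\Theta_i$ given by Lemma \ref{lem:word}.
\item For $j=N$, the target is the translation by $S^{-1}\sG(N+1)$.
\end{itemize}

\subsection{The fixed point}
Let $\Pi$ be the radial projection of $\bbR^D$ onto $\{|c|\le\alpha\}$. Consider the map
\begin{equation}\label{eq:map}
c^k_{ij}\mapsto\Pi\big(c^k_{ij}-\kappa(J_{ij}[F_k])+\kappa(J^{k*}_{ij})\big),\qquad\mu_k\mapsto\sum_{k'>k}\rho^{k'}.
\end{equation}
By \eqref{eq:crude} and the bound on the supports, it sends $\mathcal X$ into itself. It is continuous, because each $f^k$ depends continuously on finitely many of the $c^j,\mu_j$ and the series converges uniformly. The Schauder--Tychonoff theorem gives a fixed point. We use these parameters in the rest of the paper.

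\section{A Priori Estimate}\label{sec:apriori}

We now show that, at the fixed point, each generation forms the intended lens. Along the way we shall see that $\Pi$ has no effect.

\begin{proposition}\label{prop:main}
If $L_0$ is large, the following hold for every $k\ge0$.
\begin{enumerate}[label=(\Alph*)]
\item During the $k$th window, in frame $k$, the density $\rho^k$ vanishes on $|\sx|\le7/2$, and
\[
\nrm{F_k-\nb P_{c^k}}_{C^{m+1}(|\sx|\le3)}\le\theta_k^{1/2}.
\]
\item Before the $k$th window, $\rho^k(t)$ vanishes on $|x-\gamma_{k-1}(t)|\le\ell_k^{1/10}$.
\item We have $\sup_{t\le T}\nrm{f^k(t)}_{C^{2m+4}}\le\exp(L_k^{9/8})$.
\item At all times, $|\gamma_k-\gamma_{k-1}|\le\ell_k$ and $|\Gamma_k-\Gamma_{k-1}|\le\ell_k^{1/2}$, and $f^{k+1}$ is supported within $\ell_k^{1/2}$ of $\Gamma_{k-1}$. During the $k$th window, $\rho^{k+1}$ is supported within $3\ell_k$ of $\gamma_{k-1}$.
\item We have
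\[
\sup_{t\le t_k}\nrm{\rho^{k+1}(t)}_{L^\infty}\le\ell_{k+1}^{2/5},\qquad\nrm{\rho^{k+1}(t_{k+1})}_{L^\infty}\gtrsim\tau_{k+1}^{-2},\qquad\nrm{f^{k+1}(T)}_{H^1}\ge\theta_{k+1}^{-4}.
\]
\end{enumerate}
\end{proposition}

The proof occupies this section. Statements (A)--(C) are trivial for $k=0$. We assume them up to the index $k$, and prove (D), (E) for $k$ and (A)--(C) for $k+1$.

\subsection{The center of the lens}\label{ss:center}
Let $\lambda_k(t)$ be the supremum of $|\nb E^{\le k}(t,x)|$ over $|x-\gamma_k(t)|\le\ell_k^2$. We first prove, as part of the induction, that
\begin{equation}\label{eq:quiet}
\lambda_k\le\tau_k^{-2},\qquad\int_0^T(T-t)\lambda_k(t)\,dt\le\sum_{j\le k}\theta_j^{1/8},\qquad\sup|\sG|\le\theta_k^{1/4}.
\end{equation}
The $0$th window is all of $[0,T]$, so what we say about earlier times concerns $k\ge1$ only.

Suppose that $\ddot\xi=H(t)\xi$, with $H$ symmetric and $|H|\le\lambda_{k-1}$. Integrating twice and using \eqref{eq:quiet} for $k-1$, we get $\sup_{t\ge t'}|\xi(t)|\le2(|\xi|+|\dot\xi|)(t')$. Hence
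\begin{equation}\label{eq:prop}
\text{the propagator of this equation has norm at most }C\tau_{k-1}^{-2}.
\end{equation}
This holds backward in time as well, since the propagator is symplectic. By (B) and the mass bound in \eqref{eq:crude}, before the window we have
\begin{equation}\label{eq:far}
|E^k|+|\nb E^k|\le\ell_k^{3/2}\qquad\text{on }|x-\gamma_{k-1}|\le\ell_k^{1/2}.
\end{equation}
It follows that $|\Gamma_k-\Gamma_{k-1}|\lesssim\tau_{k-1}^{-2}\ell_k^{3/2}$, and so $|\sG|\le\ell_k^{1/3}$, before the window. During the window, (A) and Lemma \ref{lem:lens}(i) give
\[
|F_k|\le\theta_k^{1/2}+C|\sx|^2,\qquad|\nb F_k|\le\theta_k^{1/2}+C|\sx|.
\]
A continuity argument yields $|\sG|\lesssim N^2\theta_k^{1/2}$, and then $\lambda_k\lesssim\theta_k^{1/4}\tau_k^{-2}$ during the window. Before it, $\lambda_k\le\lambda_{k-1}+\ell_k^{3/2}$. This proves \eqref{eq:quiet}, and the first two bounds in (D).

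In particular, all the targets $J^{k*}_{ij}$ lie in $\calU$. By (A) and \eqref{eq:robust}, the argument of $\Pi$ in \eqref{eq:map} has length less than $\alpha$. The fixed point equation thus reads $\kappa(J_{ij}[F_k])=\kappa(J^{k*}_{ij})$. Both jets lie in the set where $\kappa=\Xi^{-1}$, so
\begin{equation}\label{eq:exact}
J_{ij}[F_k]=J^{k*}_{ij}\qquad\text{for all }i,j.
\end{equation}

\subsection{The tidal force}
We claim that
\begin{equation}\label{eq:tidal}
\nrm{\tilde F-\nb_xW}_{L^\infty(\mathcal Q)}\le\ell^{3/2}.
\end{equation}
For $k=0$ we have $\tilde F=0$ and $W=0$. For $k\ge1$, let $A=\exp(L_k^{9/8})$ and $\mathbf f=(f^1,\dots,f^k)$. Since $\mu_j=\sum_{j'>j}\rho^{j'}$, during the $(k+1)$st window we have
\[
\rd_t\mathbf f=\mathcal N(\mathbf f)+\mathcal R.
\]
Here $\mathcal N$ collects free transport and the interactions among the first $k$ generations. It is a time-independent polynomial map of degree two, which loses one derivative and has norm at most $A^C$ on functions supported in the unit ball. The term $\mathcal R$ is due to the later generations, which act through the smooth kernels $K_1,\dots,K_k$. By \eqref{eq:crude} and (C), $\nrm{\mathcal R}_{C^{2m+3}}\le A^C\ell^{19/10}$.

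Put $\mathbf f_0=\mathbf f(t_{k+1})$ and $\mathbf f_{j+1}(t)=\mathbf f_0+\int_{t_{k+1}}^t\mathcal N(\mathbf f_j)\,dt'$. By induction on $j\le m$, each $\mathbf f_j$ is a polynomial in $t-t_{k+1}$ with coefficients bounded by $A^C$ in $C^{2m+4-j}$, and
\[
\nrm{\mathbf f(t)-\mathbf f_j(t)}_{C^{2m+4-j}}\le A^C\big(|t-t_{k+1}|^j+\ell^{19/10}\big).
\]
We have $|t-t_{k+1}|\le\theta$ and $\theta^m\le\ell^2$. Hence the gradient field $\bar E$ generated by $\mathbf f_m$ is within $A^C\ell^{19/10}$ of $E^{\le k}$, and $\nrm{\bar E}_{C^{m+2}_{t,x}}\le A^C$. The characteristic $\bar\gamma$ of $\bar E$ through $\Gamma_k(t_{k+1})$ is within $A^C\ell^{19/10}$ of $\gamma_k$, and $\nrm{\bar\gamma}_{C^{m+2}}\le A^C$.

Now write $\bar E(t,\bar\gamma+x)-\bar E(t,\bar\gamma)$ in frame $k$, and take its Taylor polynomial of degree $m$ in $(\sigma,x)$. It equals $\nb_x\bar W$ with $\bar W$ admissible, because $A^C\le\exp(L_k^{5/4})$. It is within $A^C\ell^{19/10}$ of $\tilde F$ on $\mathcal Q$. By minimality of $W$, the quadratic mean of $\nb_x(W-\bar W)$ over $\mathcal Q$ is at most $2A^C\ell^{19/10}$. For polynomials of bounded degree, this mean controls the supremum, with a constant that is unchanged by affine maps. This proves \eqref{eq:tidal}.

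\subsection{The flow of the earlier generations}\label{ss:ref}
Fix $i$, and consider the characteristic of $F_k$ that passes through $Y_i(0)$ at $\st=0$. We call it the \emph{central} characteristic. By \eqref{eq:exact}, it passes through $Y_i(j)$ at each integer time $0\le j<N$. Hence it stays within $1/10$ of $Y_i$ on $[0,N+1]$. On $[-1,0]$ and $[N,\sT]$ it is nearly free, since
\begin{equation}\label{eq:off}
\nrm{F_k}_{C^1(|\sx|\le3)}\le\theta_k^{1/2}\qquad\text{on these two intervals.}
\end{equation}

To follow it before the window, let $\xi=x-\gamma_{k-1}$ in the original variables, and let $b=\ell_k/\tau_k$. Going backward, as long as $|\dot\xi|\le2b$ we have $|\xi(t)|\le3b(T-t)$. By \eqref{eq:quiet} and \eqref{eq:far}, $\dot\xi$ then changes by at most $3b\int(T-t)\lambda_{k-1}\,dt+\ell_k^{3/2}\le b/100$. Thus, along the central characteristic,
\begin{equation}\label{eq:before}
|\sv-d_i|\le1/10\quad\text{and}\quad2\le|\sx|\le3/\tau_k\qquad\text{for }\st\le-1.
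\end{equation}

We work in frame $k$ from now on. Passing to the original variables costs factors $\lessapprox1$. Split the time interval into
\[
I_0=[-t_k/\tau_k,0],\qquad I_j=[j-1,j]\quad(1\le j\le n),\qquad I_{n+1}=[n,\sT].
\]
For $\st\in I_j$, put $\Phi^j_\st(z)=\Phi_{\st,j'}(Y_i(j')+z)$, where $j'=\min\{j,n\}$ and $\Phi$ is the flow of $F_k$. Then
\begin{equation}\label{eq:chart}
|(D\Phi^j_\st)^{-1}|+\sum_{a=1}^{2m+4}|D^a\Phi^j_\st|\lessapprox1\qquad\text{on }|z|\le\theta^{1/2}.
\end{equation}
Indeed, before the window the linearized flow is bounded by \eqref{eq:prop} and \eqref{eq:far}. During the window $|\nb F_k|\le C$ on $|\sx|\le3$, and Gronwall's inequality over a time $O(L_k^{3/2})$ gives the bound $\Lambda^C$. By continuity, the characteristics in question stay within $\Lambda^C\theta^{1/2}$ of the central one. The higher derivatives are then bounded by using $\nrm{E^{\le k}}_{C^{2m+4}}\lessapprox1$, which follows from (C).

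The smallest width of the beam at time $j\le n$ is $r_j=\delta e^{\beta(n-j)}$. We set $r_{n+1}=r_n=\delta$. By the choice of $n$,
\[
r_0\simeq(\theta\delta)^{1/2},\qquad\delta\le r_j\le(\theta\delta)^{1/2}\le\ell^{1/2}.
\]
Introduce the norms
\[
\nrm z_j=\max\Big\{\frac{|q_\parallel|}\theta,\ \frac{|u_\parallel|}\theta,\ \frac{|q_\perp|}{r_j},\ \frac{r_j|u_\perp|}{\theta\delta}\Big\}.
\]
They satisfy $|z|/(4\theta)\le\nrm z_j\le|z|/r_j$, and $\nrm{h_iz}_j=\nrm z_{j-1}$ for $1\le j\le n$. The profile $\sff_i$ is supported in $\{\nrm z_n\le5\}$. Define
\[
\calB=\{\nrm z_n\le6\},\qquad\Psi_\st(z)=\Phi_{\st,0}\big(Y_i(0)+h_i^{-n}z\big).
\]

By \eqref{eq:exact}, on the ball $|z|\le C\theta$ each of the first $n$ steps differs from $h_i$ by $O(\theta^m)=O(\ell^2)$ in $C^1$. In the norms above, each error is $O(\ell)$. Summing over the steps, we find for $z\in\calB$ and $0\le j\le n$ that
\[
\nrm{\Psi_j(z)-Y_i(j)-h_i^{j-n}z}_j\le\ell^{1/2},\qquad\nrm{D\Psi_j(z)^{-1}\xi}_n\le2\nrm\xi_j.
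\]
Together with \eqref{eq:chart}, this gives, for $\st\in I_j$ with $0\le j\le n+1$ and $z\in\calB$,
\begin{equation}\label{eq:shape}
\Psi_\st(\calB)\subset\Phi^j_\st\big(\{|z|\le28\theta,\ |q_\perp|\le7r_j\}\big),\qquad\nrm{D\Psi_\st(z)^{-1}\xi}_n\lessapprox|\xi|/r_j.
\end{equation}
For $j=0$ we may add the constraint $|u_\perp|\le Cr_0$.

Using \eqref{eq:exact} for the remaining steps, we see that $\Phi^{n+1}_{N+1}$ has the same jet as $\sG(N+1)+\Theta_{i,0}$. So these two maps differ by $\lessapprox\theta^{m+1}$ on $|z|\le28\theta$. By \eqref{eq:tidal}, for $z\in\calB$ and throughout the $(k+1)$st window,
\begin{equation}\label{eq:aim}
\Psi_\st(z)=\sG(\st)+\Theta_{i,\sigma}(z')\qquad\text{with }\nrm{z'-z}_n\lessapprox\ell^{1/2}.
\end{equation}

\subsection{The self-field}
Next we show that the beams are hardly affected by their own field. A beam may pass through caustics, so we need to gain from integration in time. The gain comes from the following lemma, which is proved in the Appendix.

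\begin{lemma}\label{lem:sublevel}
There is an absolute constant $C_*$ such that the following holds whenever $\lambda\ge C_*$, $0<\vartheta\le\lambda^{-C_*}$, and $I$ is an interval of length at most $\lambda$. Let $X(t,z)\in\bbR^3$ be defined for $t\in I$ and $z\in\bbR^4$ with $|z|\le1/\lambda$. Suppose that $Z=(X,\rd_tX)$ satisfies
\[
|D_zZ|+|D_z^2Z|+|\rd_tD_zZ|\le\lambda,\qquad|D_zZ\,\xi|\ge|\xi|/\lambda\quad\text{for all }\xi\in\bbR^4.
\]
If $\gamma\in C^1(I)$ and $|(\gamma,\dot\gamma)(t)-Z(t,0)|\le\vartheta$ on $I$, then for all $d>0$,
\[
\big|\{(t,z):|z|\le\vartheta,\ |X(t,z)-\gamma(t)|\le d\}\big|\le\lambda^{C_*}d^{4/3}.
\]
\end{lemma}

Let $\varrho$, $\sE$ and $\mathsf B$ denote $\rho^{k+1}$, $E^{k+1}$ and $B^{k+1}$ in frame $k$. Let $(\gamma,\dot\gamma)$ be a characteristic of \eqref{eq:gen} in the support of one of the beams. Using the map $\Psi$ of that beam, write $(\gamma,\dot\gamma)(\st)=\Psi_\st(z(\st))$. The label $z(\st)$ starts in the support of the profile and solves
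\begin{equation}\label{eq:label}
\dot z=D\Psi_\st(z)^{-1}\big(0,(\sE+\mathsf B)(\st,\gamma)\big).
\end{equation}
We assume, as a bootstrap hypothesis, that all labels stay in $\calB$ up to some time. The integrals below are taken up to that time. Put $A_a=\sup_{t\le T}\nrm{f^{k+1}(t)}_{C^a}$, which is finite.

On $I_0$, \eqref{eq:shape} shows that the support of $f^{k+1}$ is covered by $\lessapprox r_0^{-2}$ balls of radius $r_0$. Each velocity section therefore has measure $\lessapprox r_0$, and
\begin{equation}\label{eq:dormant}
\nrm\varrho_{L^\infty}\lessapprox\theta^{-7}r_0,\qquad\nrm\sE_{L^\infty}\lessapprox\ell^{3/5}\qquad\text{on }I_0.
\end{equation}
The second bound is \eqref{eq:crude}.

Now let $1\le j\le n+1$ and $r=r_j$. For any beam $i$, let $X(\st,z)$ be the position component of its map $\Phi^j_\st$, restricted to the four-dimensional space $q_\perp=0$. We claim that
\begin{equation}\label{eq:sub}
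\big|\{(\st,z):\st\in I_j,\ |z|\le\Lambda^C\theta,\ |X(\st,z)-\gamma(\st)|\le d\}\big|\lessapprox d^{4/3}.
\end{equation}
If $\gamma$ belongs to beam $i$, this follows from Lemma \ref{lem:sublevel} and \eqref{eq:chart}. Suppose that $\gamma$ belongs to a beam $i'\ne i$. For $\st\le N$ we then have $|X-\gamma|\ge1/2$. For $\st\ge N$, we use \eqref{eq:off} and $D\Theta_i(0)=\mathrm{Id}$. They show that $\rd_{q_\parallel}X$ is within $1/10$ of $d_i$, and that $\rd_\st(X-\gamma)$ is within $1/10$ of $d_i-d_{i'}$. So $(\st,q_\parallel)\mapsto X-\gamma$ is bi-Lipschitz, and these times contribute at most $C\min\{1,d^2\}$. This proves \eqref{eq:sub}.

Setting $q_\perp=0$ moves a point of the support by $\lessapprox r$, and the distribution is bounded by $C\theta^{-7}$. Since $\Phi^j_\st$ preserves volume, \eqref{eq:shape} and \eqref{eq:sub} give
\begin{equation}\label{eq:mass}
\int_{I_j}\int_{|\sx-\gamma|\le d}\varrho\,d\sx\,d\st\lessapprox\theta^{-7}r^2d^{4/3}\quad(d\ge r),\qquad\int_{I_j}\sup_{|\sx-\gamma|\le r}\varrho\,d\st\lessapprox\theta^{-7}r^{1/3}.
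\end{equation}
For the second bound, let $\Sigma$ be the velocity section of the support at such a point $\sx$. Then $B(\sx,r)\times\Sigma$ lies in the $r$-neighborhood of the support, over the ball $B(\gamma,2r)$. By \eqref{eq:chart}, this neighborhood is contained in the sets $\Phi^j_\st(\{|z|\le\Lambda^C\theta,\ |q_\perp|\le\Lambda^Cr\})$ of the three beams. So the same volume count shows that the time integral of $r^3\sup_\sx|\Sigma|$ is $\lessapprox r^2r^{4/3}$.

We sum \eqref{eq:mass} over dyadic distances $d\ge r$ against $|K|\lesssim d^{-2}$ and $|\nb K|\lesssim d^{-3}$. For $\nb\sE$ we use the cancellation of $\nb K$ and the bound $|\nb\varrho|\lessapprox A_1$ at distances below $r/(2+A_1)$. The result is
\[
\int_{I_j}|\sE(\st,\gamma)|\,d\st\lessapprox\theta^{-7}r_j^{4/3},\qquad\int_{I_j}|\nb\sE(\st,\gamma)|\,d\st\lessapprox\theta^{-7}r_j^{1/3}\log(2+A_1).
\]
By \eqref{eq:shape}, \eqref{eq:label} and \eqref{eq:dormant}, the total drift of a label satisfies
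\[
\int\nrm{\dot z}_n\,d\st\lessapprox\frac{\ell^{3/5}}{r_0}+\theta^{-7}r_0^{1/3}+\frac{\ell^2}\delta.
\]
Since $\eta\le10^{-3}$, we conclude that
\begin{equation}\label{eq:drift}
\int\nrm{\dot z}_n\,d\st\le\ell^{1/20}.
\end{equation}
This closes the bootstrap on the whole time interval. Estimating $\nb\sE$ on $I_0$ by \eqref{eq:dormant} and the same logarithmic inequality, we also obtain
\begin{equation}\label{eq:grad}
\int|\nb\sE(\st,\gamma)|\,d\st\le\ell^{1/10}\log(2+A_1).
\end{equation}
Each beam stays within $\Lambda^C\theta$ of its central characteristic. In view of \S\ref{ss:ref}, this completes the proof of (D). The first bound in (E) follows from \eqref{eq:dormant}.

\subsection{The new lens}
Fix a time in the $(k+1)$st window. Let $\tilde\sff_i$ be the $i$th beam at this time, written in crossing coordinates relative to $\sG$. By \eqref{eq:aim} and \eqref{eq:drift}, $\tilde\sff_i$ is obtained from $\sff_i$ by a volume-preserving map which moves the points of the support by at most $\theta^2$ in $\nrm\cdot_n$. Introduce the variables
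\[
\st'=\sigma/\theta^2,\qquad w=R^{-1}q_\perp/\delta,\qquad\zeta=(\sigma+q_\parallel)/\delta,\qquad\hat u=u/\theta.
\]
Here $\st'$ is the time of frame $k+1$. The estimates leading to \eqref{eq:drift} apply equally to every characteristic whose initial label lies in $\{\nrm z_n\le11/2\}$. Hence \eqref{eq:profile} gives
\begin{equation}\label{eq:newprofile}
\theta^7\tilde\sff_i=g_i^{k+1}(\st'-\delta\theta^{-2}\zeta,w)\,\chi(\hat u)+O(\theta),
\end{equation}
where all terms are supported in $\{3.9\le|w|\le6,\ |\hat u|\le2\}$.

Since $|\nb_xW|\lessapprox\theta$ on the relevant region, the particle with crossing coordinates $(q,u)$ is located at $q_\perp+(\sigma+q_\parallel)(d_i+O(\theta))$ relative to $\mathsf g$. Its position in frame $k+1$ is therefore
\begin{equation}\label{eq:position}
w+\zeta e_i+O(\theta|\zeta|).
\end{equation}
This vector has length greater than $7/2$ and comparable to $1+|\zeta|$. The mass element in frame $k+1$ is
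\[
\theta^4\delta^{-3}\,\tilde\sff_i\,dq\,du=\theta^7\,\tilde\sff_i\,d\zeta\,dw\,d\hat u.
\]
We compare the field of this mass with the left side of \eqref{eq:wire}. By \eqref{eq:newprofile} and \eqref{eq:position}, the difference is bounded in $C^{m+1}$ of the ball of radius $3$ by
\[
C\int_\bbR\frac{\theta+\min\{1,\delta\theta^{-2}|\zeta|\}}{(1+|\zeta|)^2}\,d\zeta\lesssim\theta.
\]
The remaining part of $F_{k+1}$ is $\theta^4\delta^{-1}R^{-1}\tilde F(\sigma,\delta R\,\cdot)$, which is $O(\theta^4)$ in the same norm. This proves (A) for $k+1$.

We turn to (B). For $\st\le N$, the beams are at distance at least $1/2$ from $\mathsf g$, by \eqref{eq:quiet} and \S\ref{ss:ref}. On the support of $\tilde\sff_i$ we have $q_\parallel\le\theta^2/2+\theta^3$. So at time $\sigma=-\theta^2$ the $i$th beam lies in $(\sx-\mathsf g)\cdot d_i\le-\theta^2/3$. This quantity increases along the beam for $\st\ge N$, so the same bound holds for $N\le\st\le N+1-\theta^2$. Since $\ell_k\theta^2/3>\ell^{1/10}$, we obtain (B) for $k+1$.

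At $\st'=0$, formulas \eqref{eq:newprofile} and \eqref{eq:position} show that the ball of radius $8$ in frame $k+1$ carries mass at least $1$. This is the second bound in (E). At the final time, Poincar\'e's inequality in $q_\perp$ gives
\[
\nrm{\nb\tilde\sff_i}_{L^2}\gtrsim\delta^{-1}\nrm{\tilde\sff_i}_{L^2}=\delta^{-1}\nrm{\sff_i}_{L^2}\gtrsim\delta^{-1}\theta^{-7}(\theta^2\delta^2\theta^3)^{1/2}=\theta^{-9/2}.
\]
The three beams have disjoint supports in phase space, and returning to the original variables costs a factor $\lessapprox1$. This proves the third bound in (E).

\subsection{Higher derivatives}
Consider the linearized flow of \eqref{eq:gen}, between any two times, along a characteristic in the support of $f^{k+1}$. Before the $k$th window, we treat $\nb\sE$ and $\nb\mathsf B$ as perturbations of the flow bounded by \eqref{eq:prop} and \eqref{eq:far}. During the window we use $|\nb F_k|\le C$ and $N\lesssim\log(1/\ell)$. By \eqref{eq:grad} and Gronwall's inequality, the linearized flow has norm at most $\ell^{-C}(2+A_1)^{1/2}$.

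By \eqref{eq:data} and \eqref{eq:chart}, $\nrm{f^{k+1}(0)}_{C^{2m+4}}\le\ell^{-C}$. Hence $A_1\le\ell^{-C}(2+A_1)^{1/2}$, so both $A_1$ and the linearized flow are bounded by $\ell^{-C}$. Now differentiate \eqref{eq:gen} $a$ times, with $2\le a\le2m+4$. The terms containing $D^af^{k+1}$ form the transport equation of a tensor, whose propagator is bounded by the $a$th power of the linearized flow. Therefore
\[
A_a\le\ell^{-C}(1+A_{a-1})\Big(1+\sup_{t\le T}\nrm{E^{k+1}}_{C^a}\Big).
\]
Schauder's estimate and interpolation give $\nrm{E^{k+1}}_{C^a}\lesssim\nrm{\rho^{k+1}}_{C^{a-1,1/2}}\lesssim(A_{a-1}A_a)^{1/2}$. By induction on $a$, we conclude that $A_{2m+4}\le\ell^{-C}\le\exp(L_{k+1}^{9/8})$. This is (C) for $k+1$, and Proposition \ref{prop:main} is proved. \qed

\section{Regularity and Blow-up of Solution}\label{sec:blowup}

We need to know that regularity persists while the density is bounded.

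\begin{lemma}\label{lem:persist}
Let $1<s'<2$. Suppose that $f$ has uniformly compact support on $[0,T']$, that its density $\rho$ is bounded, and that $f$ is transported by the flow of the force $E=K*\rho+E^0$, where $E^0\in C([0,T'];C_c^\infty)$. If $f(0)\in W^{1,7/2}\cap H^{s'}$, then $f\in L^\infty([0,T'];W^{1,7/2}\cap H^{s'})$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $f$. The force is log-Lipschitz. Hence the flow preserves volume, and it is H\"older continuous of exponent $13/14$ over time intervals of some fixed length. Recall that
\[
|f(0,z)-f(0,z')|\le|z-z'|\,(M(z)+M(z'))\qquad\text{a.e.},
\]
where $M\in L^{7/2}$ is a multiple of the maximal function of $|\nb f(0)|$. On the first such interval it follows that $\nrm{f(t,\cdot+y)-f(t)}_{L^{7/2}}\lesssim|y|^{13/14}$. The same bound holds for $\rho(t)$, so $\rho(t)\in C^{1/14}$ by Besov embedding in $\bbR^3$. Then $E$ is Lipschitz, the flow is bi-Lipschitz, and $f(t)$ is bounded in $W^{1,7/2}$. Finitely many repetitions cover $[0,T']$.

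Consequently $\nb E$ is bounded in $L^\infty$ and $\nb^2E$ is bounded in $L^3$. Since $H^1(\bbR^6)\subset L^2_vL^6_x$, multiplication by $\nb E$ is bounded on $L^2(\bbR^6)$ and on $H^1(\bbR^6)$. So is composition with the flow. By interpolation, both are bounded on $H^{s'-1}$. The gradient $\nb f$ solves a linear transport equation whose zeroth order coefficients are constants and entries of $\nb E$. Its Duhamel series therefore converges in $L^\infty([0,T'];H^{s'-1})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f=\sum_{k\ge1}f^k$. By \eqref{eq:crude} and $8\eta\le1/p$, we have $\nrm{f^k}_{L^p}\le\ell_k^{9/(10p)}$. So the series converges in $C([0,T];L^p)$. For large $L_0$, the $L^p$ norm, the size of the support and $T$ are all smaller than $\varepsilon$. By (D), the supports of $f^k(t)$ shrink to the point $\lim_k\Gamma_k(t)$. Hence $f(t)$ is smooth away from this point, and (i) holds.

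We check that the mollification in $B^k$ has no effect. Let $k'>k\ge1$. By (D), $\rho^{k'}$ is supported within $3\ell_k$ of $\gamma_{k-1}$ during the $k$th window, and within $\ell_k^{1/2}$ of $\gamma_{k-1}$ before it. By (A) and (B), the supports of $\rho^k$ and $\rho^{k'}$ are then always at least $\ell_k/2$ apart. Thus \eqref{eq:newton} gives $B^k=\sum_{k'>k}E^{k'}$ on the support of $f^k$. All generations are therefore transported by the same force $K*\rho+E^0$. In particular, $f$ solves \eqref{eq:VP} on $[t_1,T]$.

By the first bound in (E), $\rho$ is bounded on $[0,T']$ for each $T'<T$. At time $0$, each beam of $f^{k+1}$ is the image, under a map satisfying \eqref{eq:chart}, of a bump of height $O(\theta^{-7})$. This bump has four widths comparable to $r_0\le\ell^{1/2}$, and it varies more slowly in the other two directions. Thus $\nrm{f^{k+1}(0)}_{W^{a,b}}\lessapprox\theta^{-7}r_0^{4/b-a}$ for $a=0,1,2$ and $2\le b\le4$. With $s'=(s+2)/2$, interpolation gives
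\[
\nrm{f^{k+1}(0)}_{H^{s'}}\lessapprox\ell^{(2-s)/4-7\eta}\le\theta^3,\qquad\nrm{f^{k+1}(0)}_{W^{1,7/2}}\lessapprox\ell^{1/14-7\eta}\le\theta^3.
\]
These bounds are summable in $k$, so Lemma \ref{lem:persist} applies. Interpolating with $f\in C([0,T];L^2)$, we get $f\in C([0,T);H^s)$. Since $W^{1,7/2}(\bbR^3)\subset C^{1/7}$, we also get (ii).

The functions $f^k(T)$ have mutually separated supports, and their $H^1$ norms tend to infinity by (E). Hence $f(T)\notin H^1$. As $f(t)\to f(T)$ in $L^2$, weak lower semicontinuity forces $\nrm{f(t)}_{H^1}\to\infty$ as $t\uparrow T$. Finally, (E) and $T-t_k\ge N_k\tau_k$ give
\[
(T-t_k)^2\nrm{\rho(t_k)}_{L^\infty}\gtrsim N_k^2\to\infty.
\]
This proves (iii). Translating the interval $[t_1,T]$ to start at time $0$ completes the proof.
\end{proof}

\appendix

\section{Proof of the Control Lemma}

\begin{proof}[Proof of Lemma \ref{lem:control}]
Consider the systems $\ddot x=Q(t)x$ on intervals $[0,T_0]$, where $T_0>0$ is arbitrary and $Q\in C_c^\infty((0,T_0))$ takes values in the symmetric traceless matrices. Let $M(t)\in\Sp$ be the fundamental matrix. The endpoints $M(T_0)$ form a semigroup $\mathcal S$.

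We first show that $\mathcal S$ is dense in $\Sp$. Its closure contains forward free transport. Taking short strong pulses, we see that it also contains the kicks $(x,v)\mapsto(x,v+Qx)$ with $Q$ traceless. Let $\mathcal C$ be the set of quadratic Hamiltonians whose forward flows lie in $\overline{\mathcal S}$. By Trotter's formula, $\mathcal C$ is a closed convex cone. It is invariant under composition with traceless kicks, because these form a group. As $|v|^2\in\mathcal C$, we get $b^{-2}|v+bQx|^2\in\mathcal C$, and letting $b\to\infty$ gives $|Qx|^2\in\mathcal C$. Summing over $Q=\operatorname{diag}(1,-1,0)$ and its permutations, we find $|x|^2\in\mathcal C$. The flow of $|x|^2+b|v|^2$ is periodic for $b>0$, so its negative lies in $\mathcal C$ too. Letting $b\to0$ gives $-|x|^2\in\mathcal C$. Hence $\overline{\mathcal S}$ contains the kicks with arbitrary symmetric $Q$, as well as the map $(x,v)\mapsto(v,-x)$. These generate $\Sp$.

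For each $1\le\nu\le m+1$, the homogeneous polynomials of degree $\nu$ on $\bbR^6$ form an irreducible representation of $\Sp$, and $\calH$ contains a nonzero one. So there are finitely many $M_a\in\Sp$ such that the polynomials $\phi\circ M_a$, with $\phi\in\calH$, span $\calP$. This property is stable under small changes of the $M_a$. By density and concatenation, there is a choice of $Q$ for which
\begin{equation}\label{eq:span}
\operatorname{span}\{\phi\circ M(t):\phi\in\calH,\ 0<t<T_0\}=\calP.
\end{equation}

Suppose that the potential is perturbed by $\phi\in C_c^\infty((0,T_0);\calH)$. The first variation of the endpoint map, composed with $M(T_0)^{-1}$, is the Hamiltonian vector field of
\begin{equation}\label{eq:variation}
-\int_0^{T_0}\phi(t)\circ M(t)\,dt.
\end{equation}
By \eqref{eq:span}, these integrals fill $\calP$. In particular, $Q\mapsto M(T_0)$ is a submersion at our choice of $Q$. So the endpoints of nearby systems, which still satisfy \eqref{eq:span}, cover a nonempty open set $\mathcal O\subset\Sp$. By density, $\mathcal O^{-1}$ meets $\mathcal S$. One more concatenation gives a system that satisfies \eqref{eq:span} and has $M(T_0)=\mathrm{Id}$. Both properties survive a rescaling of time, so we may take $T_0=1$.

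Choose $\varphi_1,\dots,\varphi_D\in C_c^\infty((0,1);\calH)$ whose integrals \eqref{eq:variation} form a basis of $\calP$. Put
\[
\phi_c=\tfrac12x\cdot Q(t)x+\sum_{a=1}^Dc_a\varphi_a.
\]
The lemma follows from the inverse function theorem.
\end{proof}

\section{Proof of the Sublevel Set Estimate}

\begin{proof}[Proof of Lemma \ref{lem:sublevel}]
We may assume $d\le1$. Splitting $I$, we may also assume $|I|\le\lambda^{-9}$. For $|z|\le\lambda^{-9}$, the matrix $D_zZ$ is then within $2\lambda^{-8}$ of one of its values $(A,A')$, where $A,A':\bbR^4\to\bbR^3$. Write $V=\rd_tX$ and $Y=X-\gamma$.

Suppose first that the second singular value of $A$ is at least $\lambda^{-4}$. At each time, $Y$ is then bi-Lipschitz on a family of parallel two-dimensional slices. So the measure in question is at most $C\lambda^8d^2$.

Suppose now that it is less than $\lambda^{-4}$. Since $A'$ has a kernel, the first singular value of $A$ is at least $1/\lambda$. Take the corresponding direction as the $z_1$-axis, put $e=Ae_1/|Ae_1|$, and write $z=(z_1,\hat z)$. On $z_1=0$ we have $|A\hat z|\le\lambda^{-4}|\hat z|$, and so $|A'\hat z|\ge|\hat z|/(2\lambda)$. Thus $A'$ maps this hyperplane onto $\bbR^3$. We can therefore choose the $z_2$-axis so that $A'e_2$ is a positive multiple of a unit vector $\nu\perp e$.

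We have $e\cdot\rd_{z_1}X\ge1/(2\lambda)$. So for $t\in I$ and $|\hat z|\le2\vartheta$, the equation $e\cdot Y=0$ has a unique solution $z_1=\zeta(t,\hat z)$, and $|\zeta|\le C\lambda^2\vartheta$. Set $y(t,\hat z)=\nu\cdot Y(t,\zeta,\hat z)$. Then
\begin{equation}\label{eq:reduce}
|Y(t,z)|\le d\quad\Longrightarrow\quad|z_1-\zeta|\le2\lambda d\quad\text{and}\quad|y|\le3\lambda^2d.
\end{equation}
Implicit differentiation gives
\[
\rd_ty=(\nu-\varkappa e)\cdot(V-\dot\gamma),\qquad\varkappa=\frac{\nu\cdot\rd_{z_1}X}{e\cdot\rd_{z_1}X}=O(\lambda^{-7}),\qquad\rd_{z_2}\zeta=O(\lambda^{-3}).
\]
Since $|V-\dot\gamma|\le C\lambda^3\vartheta$ at these points, we find
\[
\rd_{z_2}\rd_ty=\nu\cdot A'e_2+O(\lambda^{-2})+O(\lambda^C\vartheta)\ge\frac1{4\lambda}.
\]

We finish with a rectangle argument, as in \cite{CCW}. Fix $z_3,z_4$, and let $\Sigma(z_2)=\{t\in I:|y|\le3\lambda^2d\}$. If $t,t'\in\Sigma(z_2)\cap\Sigma(z_2')$, integrating the mixed derivative over the rectangle gives $|t-t'||z_2-z_2'|\le48\lambda^3d$. By the Cauchy--Schwarz inequality in $t$,
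\[
\Big(\int|\Sigma(z_2)|\,dz_2\Big)^2\le\iint|\Sigma(z_2)\cap\Sigma(z_2')|\,dz_2\,dz_2'\le\iint\min\Big\{1,\frac{48\lambda^3d}{|z_2-z_2'|}\Big\}\,dz_2\,dz_2'\le C(\lambda^3d)^{2/3}.
\]
Together with the restriction on $z_1$ in \eqref{eq:reduce}, this bounds the measure by $C\lambda^2d^{4/3}$.
\end{proof}

\end{document}
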